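\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\area}{area}
\def\Rat{\mathrm{Rat}}
\def\C{\mathbb C}
\def\VV{\mathcal V}
\def\NN{\mathcal N}
\def\sm{\setminus}
\def\al{\alpha}
\def\vep{\varepsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\La{\Lambda}
\def\db{\bar\partial}
\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Defn}{Definition}

\begin{document}
\title[Typical rational maps]{Typical rational maps are hyperbolic, stochastic or almost renormalizable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
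We prove that Lebesgue almost every rational map of degree $d\geq2$ is hyperbolic, or is a Collet--Eckmann map whose critical orbits are dense in the sphere, or is almost renormalizable, with a constant depending only on $d$. The maps that are neither Collet--Eckmann nor almost renormalizable form a set of positive Hausdorff codimension.
\end{abstract}
\maketitle

\section*{Introduction}

Write $\Rat_d$ for the space of rational maps of degree $d\geq2$, which has real dimension $4d+2$, and $J(f)$ for the Julia set of $f$. A map without parabolic cycles is {\em Collet--Eckmann} if $|(f^n)'(v)|$ grows exponentially for each critical value $v\in J(f)$ whose orbit contains no critical point. Hyperbolic maps are included. We call a Collet--Eckmann map {\em stochastic} if all its critical orbits are dense in $\hat\C$. Then $J(f)=\hat\C$, and $f$ has an exponentially mixing invariant probability which is absolutely continuous with respect to area \cite{PRL}.

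\begin{Defn}
A map $f$ is {\em $K$-almost renormalizable} if there are distinct critical values $v_0,\dots,v_{p-1}\in J(f)$, $p\geq1$, with the following property. For every $\delta>0$ there are radii $0<r_i<\delta$ and times $n_i\geq1$ such that
\[
f^{n_i}(B(v_i,r_i))\subset B(v_{i+1},Kr_{i+1}),\qquad i\in\mathbb Z/p\mathbb Z .
\]
\end{Defn}

The model is an infinitely renormalizable map with bounded geometry, such as the Feigenbaum polynomial. Our results are the following.

\begin{Main}\label{A}
There is $K=K(d)$ such that Lebesgue almost every $f\in\Rat_d$ is hyperbolic, stochastic or $K$-almost renormalizable.
\end{Main}

\begin{Main}\label{B}
With the same $K$, the set of $f\in\Rat_d$ which are neither Collet--Eckmann nor $K$-almost renormalizable has Hausdorff dimension strictly less than $4d+2$.
\end{Main}

By the Schwarz lemma, the inclusions in the definition give $\prod_i|(f^{n_i})'(v_i)|\leq(2K)^p$. Hence a fixed lower bound on the derivatives typically forces exponential growth. Outside a set of positive codimension, a map with
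\[
\liminf_{n\to\infty}|(f^n)'(v)|>2K\quad\text{for all critical values }v\in J(f)
\]
is Collet--Eckmann, and almost every such map is hyperbolic or stochastic. This contains the theorem of M.~Aspenberg \cite{A1} that Misiurewicz maps have measure zero, which was the starting point of this paper.

It is conjectured that almost every rational map is hyperbolic or non-uniformly expanding (see \cite{ABC}). We do not prove that the almost renormalizable maps have measure zero; Theorem~\ref{A} reduces the conjecture to that statement. For real quadratic maps, M.~Lyubich made the corresponding reduction in \cite{L1} and removed the renormalizable case in \cite{L2}, and A.~Avila and C.~G.~Moreira \cite{AM} obtained the Collet--Eckmann condition. Almost every polynomial $z^d+c$ is hyperbolic or infinitely renormalizable, by M.~Shishikura for $d=2$ and by \cite{ALS} in general. These results concern one critical point, and they use the Yoccoz puzzle, which a general rational map does not have.

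In $\Rat_d$, M.~Rees \cite{Re} found a set of ergodic maps of positive measure, and Collet--Eckmann maps with $J(f)=\hat\C$ have positive measure by \cite{A2}; see also \cite{AGMV}. The closest results that we know are \cite{A3} and \cite{ABC}. They show that a slowly recurrent Collet--Eckmann map is a density point of Collet--Eckmann maps or of hyperbolic maps. There, exponential growth and slow recurrence are assumptions on the starting map. Typical maps for the bifurcation measure are described in \cite{BH}, but that measure is singular to Lebesgue measure.

We first show that a map which is not almost renormalizable has a nest of nice sets in the sense of J.~Rivera-Letelier \cite{RL}. We then prove that its critical values unfold transversally, without the summability assumed by G.~Levin \cite{Le}. This gives polydisks in parameter space which replace the parapuzzle. In them we exclude parameters with frequent deep returns, in the spirit of \cite{BC}, \cite{Ts} and \cite{GaS}. Density of the critical orbits comes from the passage to the large scale used in \cite{A1}.

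\section{Some definitions}

A map is {\em generic} if its critical points are simple, their orbits are infinite and pairwise disjoint, and no cycle is indifferent. The other maps lie in countably many proper real algebraic subsets, so they have dimension at most $4d+1$. For generic $f$, let $\VV=\VV(f)$ be the set of critical values in $J(f)$. The remaining critical orbits stay away from $J(f)$. If $\VV$ is empty then $f$ is hyperbolic, so we assume that $m=\#\VV\geq1$.

Conjugate so that $\infty$ is a repelling fixed point and $0,1$ are repelling periodic points. The nearby maps for which these three points stay in place form a complex manifold $\NN$ of dimension $2d-2$. We take $\NN$ so small that the critical values $v(g)$, $g\in\NN$, are distinct and holomorphic, and that the attracted ones stay attracted. Locally $\Rat_d$ is the product of $\NN$ and the M\"obius group, and countably many such $\NN$ suffice for each $m$.

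The letter $C$ and the $O$-terms stand for constants depending only on $d$. Put $\al=4^{-d}$. We choose $\vep>0$ small in terms of $d$, then $\theta>0$ small in terms of $\vep$ and $d$, and set
\[
\ell=\log(1/\theta),\quad \ka_0=\theta^{10},\quad M=\theta^{-100/\al},\quad \eta=M^{-1/3},\quad K=8M .
\]
Constants $C_f$ may depend on all of these and on $f$.

Until Section~\ref{growth} we use the Euclidean metric. Let $E$ be the set of generic $f\in\NN$ with $\#\VV(f)=m$ which are not $4M$-almost renormalizable in this metric. A conformal change of metric alters the constant by less than a factor $2$, so it is enough to study $E$.

A {\em pullback of order $n$} of a set $B$ is a component of $f^{-n}(B)$. Unless we say otherwise, $n\geq1$. Let $W^+\subset\C$ be simply connected, let $\varphi:W^+\to B(x,r)$ be proper of degree at most $2$, and let $W\subset W^+$ be connected with $\varphi(W)\subset B(x,tr)$. The Koebe theorem and the form of a Blaschke product give
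\begin{equation}\label{koebe}
\diam W\leq C\sqrt t\,(1-t)^{-C}\dist(W,\partial W^+).
\end{equation}
This applies to $f^n$ on a pullback $W^+$ of a small disk if none of the sets $f^j(W^+)$, $0<j<n$, contains a critical value.

Holomorphic motions $h_g$ of $\hat\C$ will fix $0,1,\infty$. Their Beltrami coefficients $\mu_g$ are holomorphic in $g$ \cite{BR}. If $h$ fixes these points and $\|\mu\|_\infty\leq1/4$, then H\"older continuity and the Schwarz lemma in $\mu$ give
\begin{equation}\label{qc}
|h(z)-z|\leq C\|\mu\|_\infty|z|^{1/2}\qquad\text{for }|z|\leq3 .
\end{equation}

We need two known theorems. A point $z\in J(f)$ is {\em conical} if, for some $r>0$ and infinitely many $n$, the disk $B(f^n(z),r)$ pulls back univalently to $z$.

\begin{Thm}[\cite{BR}, \cite{Su}, \cite{Mi}]\label{ext}
A holomorphic motion of a closed set over the unit ball of a complex Banach space extends to a holomorphic motion of $\hat\C$ over the ball of radius $1/3$. In particular, the extension has $\|\mu_x\|_\infty\leq3\|x\|$.
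\end{Thm}

\begin{Thm}[\cite{Mc}, \cite{RvS}]\label{lf}
If $f$ is not a Latt\`es map and almost every point of $J(f)$ is conical, then $J(f)$ carries no invariant line field.
\end{Thm}

\section{Expansion}

Fix $f\in E$. Inequalities between vectors $s=(s_v)_{v\in\VV}$ are meant coordinatewise. All disks about $\VV$ below are small in terms of $f$. In particular they are disjoint for different $v$, and they avoid the orbits of $0,1,\infty$ and the closures of the critical orbits in the Fatou set.

\begin{Def}
A small vector $s$ of radii is a {\em gap} if there are no $v,v'\in\VV$ and $n\geq1$ with $f^n(B(v,s_v))\subset B(v',Ms_{v'})$.
\end{Def}

We call $B=B(x,r)$ a {\em Whitney disk} of a disk $B^*$ if $B(x,4r)\subset B^*$. Its double $2B$ is covered by $N_0$ Whitney disks, where $N_0$ is an absolute constant. The next proof adapts the covering argument of Ma\~n\'e \cite{Ma}; see also \cite{ST}.

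\begin{Lem}\label{whitney}
There is an absolute constant $C_0\geq10$ such that, if $s$ is a gap, every pullback $W$ of a Whitney disk $B$ of $B(v',Ms_{v'})$ satisfies
\[
\diam W\leq C_0\max(s_v,\dist(v,W))\qquad\text{for all }v\in\VV .
\]
\end{Lem}

\begin{proof}
We use induction on the order $n$. Let $W_j^+$ be the pullback of $2B$ of order $j$ containing $f^{n-j}(W)$.

Suppose that no $W_j^+$ with $0<j<n$ contains a critical value. By \eqref{koebe}, for a suitable $C_0$ the set $W_n^+$ contains the $(2/C_0)\diam W$-neighborhood of $W$. If the estimate failed, $W_n^+$ would contain $B(v,s_v)$, and $s$ would not be a gap.

Otherwise take the least such $j$, with $v''\in W_j^+$. The degree of $f^j$ on $W_j^+$ is at most $2$, so $W_j^+$ is covered by $2N_0$ pullbacks of order $j$ of Whitney disks. Apply the induction hypothesis along chains of these sets starting at $v''$. We get $W_j^+\subset B(v'',Cs_{v''})$, which is a Whitney disk since $M$ is large. So $W$ lies in a pullback of order $n-j$ of a Whitney disk, and the induction hypothesis applies again.
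\end{proof}

\begin{Lem}\label{first}
Let $s$ be a gap and $C_0<L\leq L'/2\leq M/8$. Let $P$ be connected, and suppose that $n\geq1$ is the first time when $f^n(P)$ is contained in some $B(v',Ls_{v'})$. Let $P^+\supset P$ be the pullback of $B(v',L's_{v'})$ of order $n$. Then no $f^j(P^+)$ with $0<j<n$ contains a critical value, and
\[
\diam P\leq C\sqrt{L/L'}\,\dist(P,\partial P^+).
\]
\end{Lem}

\begin{proof}
If $v\in f^j(P^+)$, then $f^j(P)\subset B(v,Ls_v)$ by Lemma~\ref{whitney}, against the choice of $n$. Now use \eqref{koebe}.
\end{proof}

Take $L'=M/4$ and apply Lemma~\ref{whitney} to $P^+$. For every pullback $P$ of $B(v',Ls_{v'})$ which meets $B(v,10s_v)$ we obtain
\begin{equation}\label{small}
\diam P\leq C\sqrt{L/M}\,s_v,\qquad\text{and}\qquad \diam P\leq\eta s_v\ \text{ if }L\leq10 .
\end{equation}

\begin{Lem}\label{levels}
There is a sequence of gaps $s^0,s^1,\dots$, with $s^0$ arbitrarily small, such that $\theta s^i\leq s^{i+1}\leq\theta^\al s^i$.
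\end{Lem}

\begin{proof}
Let $\sigma$ be a vector of radii. A {\em chain} is a sequence $(v_0,r_0),\dots,(v_k,r_k)$, $k\geq0$, with distinct $v_j\in\VV$ and $r_k=\sigma_{v_k}$, in which each $B(v_j,r_j)$, $j<k$, is mapped into $B(v_{j+1},4Mr_{j+1})$ by a positive iterate. Let $t_v$ be the supremum of $r_0$ over the chains with $v_0=v$. Since $\VV\subset J(f)$, we have $t\to0$ as $\sigma\to0$.

If $t$ is small, then $2t$ is a gap. Indeed, suppose that an iterate maps $B(v,2t_v)$ into $B(v',2Mt_{v'})$, and take a chain from $v'$ with $r_0>t_{v'}/2$. If $v$ does not occur in it, we can put $(v,2t_v)$ in front, which contradicts the definition of $t_v$. If $v=v_j$, then $r_j\leq t_v$, and $v_0,\dots,v_j$ form a cycle as in the definition of almost renormalizability. For $f\in E$ there are no such cycles with small radii.

This gives $s^0$. Given a gap $s$, take $\sigma=\theta s$. If $r_{j+1}\leq\beta s_{v_{j+1}}$ with $\theta\leq\beta\leq1/32$, then $r_j\leq C\sqrt\beta\,s_{v_j}$ by \eqref{small}. Since $k\leq2d-3$, we get $\theta s\leq 2t\leq C\theta^{8\al}s\leq\theta^\al s$.
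\end{proof}

We fix such a sequence $s^i=s^i(f)$ for each $f\in E$. Apply Lemma~\ref{first} to $s^i,s^{i-1},\dots,s^1$ with $L=C_0+1$ and $L'=\theta^{-\al}$, and then Lemma~\ref{whitney} to $s^0$. For every pullback $P$ of $B(v,2s^i_v)$ this yields
\begin{equation}\label{decay}
\diam P\leq C_f(C\theta^{\al/2})^i(1+\dist(0,P)).
\end{equation}

\subsection{Nice sets}
A union $D$ of small connected open neighborhoods $D_v$ of the points $v\in\VV$ is {\em nice} if $\partial D$ is contained in
\[
\La(D)=\{z:f^n(z)\notin D\text{ for all }n\geq1\}.
\]
The components of $\hat\C\sm\La(D)$ are then pullbacks of $D$. We say that $D$ has {\em size} $s$ if $B(v,s_v)\subset D_v\subset B(v,2s_v)$ for all $v$. A set $D'$ is {\em subordinate} to $D$ if $\overline{D'}\subset D$ and $\partial D'\subset\La(D)$. The following construction is that of \cite{RL}.

\begin{Lem}\label{nice}
Let $s$ be a gap. There is a nice set of size $s$. Moreover, let $D$ be nice with
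\begin{equation}\label{rough}
B(v,s_v/10)\subset D_v\subset B(v,10s_v),\qquad v\in\VV,
\end{equation}
and let $\theta^2s\leq s'\leq s/40$. Then there is a nice set of size $s'$ subordinate to $D$.
\end{Lem}

\begin{proof}
Put $B=\bigcup_vB(v,s_v)$ and $O_N=\bigcup_{0\leq n\leq N}f^{-n}(B)$. We show by induction that the component of $O_N$ containing $v$ lies in $B(v,2s_v)$. Let $X$ be a component of $\bigcup_{1\leq n\leq N}f^{-n}(B)$ meeting $B(v,s_v)$, and let $j\geq1$ be the first time when $f^j(X)$ meets $B$. Then $f^j(X)\subset O_{N-j}$, so $f^j(X)\subset B(v',2s_{v'})$ for some $v'$. By \eqref{small}, $\diam X\leq\eta s_v$, which completes the induction. The components of $\bigcup_NO_N$ that meet $\VV$ form the required nice set.

For the second statement, add to $B(v,s'_v)$ the components of $\hat\C\sm\La(D)$ which meet it, and use \eqref{small}.
\end{proof}

\begin{Lem}\label{away}
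If $U$ is a neighborhood of the critical points in $J(f)$, then $f$ is uniformly expanding on the set of points of $J(f)$ whose orbits avoid $U$. The Fatou set is a union of attracting basins.
\end{Lem}

\begin{proof}
Take a gap $s$ so small that the critical components of the sets $f^{-1}(B(v,s_v))$ lie in $U$. Let $B^*$ be a spherical disk of radius $r$ about $y\in J(f)$. Consider pullbacks of Whitney disks $B$ of $B^*$ along which $2B$ pulls back univalently. Their spherical diameters tend to $0$ uniformly with $r$. Otherwise a subsequence of the iterates would converge to $y$ on some disk, and this is impossible without parabolic cycles.

We claim that, for small $r$, every pullback $W$ of order $n\geq0$ of a Whitney disk $B$ which meets $B(v,s_v)$ has diameter at most $\eta s_v$. Define $W_j^+$ as in Lemma~\ref{whitney}. If no $W_j^+$ with $0\leq j<n$ contains a critical value, the claim follows from the previous paragraph, applied to $f(W)$ when $n\geq1$. Otherwise the first one that contains some $v'$ is covered by $N_0$ pullbacks of Whitney disks. By induction it lies in $B(v',s_{v'})$, and \eqref{small} proves the claim.

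Hence $B(y,r/4)$ pulls back univalently along every orbit that avoids $U$. By compactness, such orbits in $J(f)$ admit univalent pullbacks of disks of a fixed radius. These pullbacks shrink uniformly, which gives the expansion.

It remains to exclude a cycle of Herman rings. If it met a sufficiently small nice set $D$, an invariant curve would meet both $D$ and $\partial D$. This contradicts niceness, since orbits are dense in the curve. So the boundary of the cycle is an expanding set. Then the invariant curves near it are expanded, which is absurd.
\end{proof}

\subsection{A random walk on the levels}
Choose nice sets $D^i$ of size $s^i$, with $D^{i+1}$ subordinate to $D^{i^-}$, where $i^-=\max(i-1,0)$. Put
\[
V^i=f^{-1}(D^i),\qquad \hat V^i=f^{-1}\Bigl(\bigcup_vB(v,4s_v^i)\Bigr).
\]
As in \cite{BKNS}, we follow an orbit by a walk. A point $z\in V^0$ starts in the state $(n,i)=(0,0)$. From the state $(n,i)$ it moves to $(n,i+1)$ if $f^n(z)\in V^{i+1}$. Otherwise it moves to $(n',i^-)$, where $n'>n$ is its next visit to $V^{i^-}$. If there is no such visit, it stops.

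\begin{Lem}\label{walk}
The points which make $k$ steps form a disjoint union of domains $U$, on each of which the $k$-th state $(n_U,i_U)$ is constant. The map $f^{n_U}$ sends $U$ onto a component of $V^{i_U}$, and its inverse extends univalently to the corresponding component of $\hat V^{i_U}$. For any $\Gamma\geq4$ depending only on $d$, and $\theta$ small,
\[
\diam U\leq C_f(C\theta^{\al/2})^k,\qquad \sum_U\Gamma^{i_U}\area U\leq C_f .
\]
Almost every point of $J(f)$ is conical, and almost every point that stops lies in the Fatou set.
\end{Lem}

\begin{proof}
Let $\zeta\in V^i\sm V^{i+1}$ first return to $V^{i^-}$ at time $p$. Let $P\subset\hat P$ be the pullbacks of order $p$ of $V^{i^-}$ and $\hat V^{i^-}$ containing $\zeta$. By subordination, $P\subset V^i\sm V^{i+1}$ and the return time is constant on $P$. If $f^j(\hat P)$ contained a critical point for some $j<p$, then \eqref{small} would give $f^j(\zeta)\in V^{i+1}$, which is false. So $f^p$ is univalent on $\hat P$. By \eqref{small} applied to $f(\hat P)$, the set $\hat P$ lies in $\hat V^i$ and has hyperbolic diameter $O(\theta^{\al/2})$ there. The same holds for the components of $\hat V^{i+1}$. Composing these branches gives the domains $U$ and the bound on their diameters.

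By the Koebe theorem, the part of $U$ on which the level increases has relative area at most $C\theta^\al$. So the sum $S_k$ in the statement satisfies
\[
S_{k+1}\leq(C\theta^\al\Gamma+\Gamma^{-1})S_k+\area V^0,
\]
and it is bounded. By Fatou's lemma, almost every point that never stops returns infinitely often to some fixed level, and so it is conical. Points of $J(f)$ that stop, or never enter $V^0$, eventually land in one of the expanding sets of Lemma~\ref{away}. These sets have zero area.
\end{proof}

By Theorem~\ref{lf}, no $f\in E$ has an invariant line field on its Julia set.

\section{Transversality}

Let $\Delta\subset\NN$ be a simply connected neighborhood of $f\in E$, and let $D$ be nice for $f$.

\begin{Def}
A {\em $D$-motion} is a holomorphic motion $h_g$ of $\hat\C$ over $\Delta$, based at $f$, such that $g\circ h_g=\tilde h_g\circ f$ for a holomorphic motion $\tilde h_g$ which equals $h_g$ outside $D$.
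\end{Def}

\begin{Lem}\label{glue}
Let $D'$ be equal or subordinate to $D$, and put $Z=\La(D)\sm D'$. Let $\psi_g$ be a holomorphic motion of $\hat\C$ with $\psi_g(v)=v(g)$ for all critical values, and $g\circ\psi_g=\psi_g\circ f$ on $Z$. Then there is a $D'$-motion $h_g$ which equals $\psi_g$ on $Z$ and has no larger dilatation.
\end{Lem}

\begin{proof}
Put $k^0=\psi$. Given a motion $k^n$ equal to $\psi$ on $Z$, let $\tilde k^n$ be $\psi$ on $D'$ and $k^n$ elsewhere. This is a holomorphic motion, since $\partial D'\subset Z$. It respects the critical values, so it lifts to a motion $k^{n+1}$ with $g\circ k_g^{n+1}=\tilde k_g^n\circ f$. Since $f(Z)\subset Z$, we have $k^{n+1}=\psi$ on $Z$. The dilatations never exceed that of $\psi_g$. The sequence $k^n_g(z)$ is eventually constant if the orbit of $f(z)$ meets $D'\cup Z$, and every orbit which meets $D'$ or is attracted to a cycle does so. Such points are dense, so $k^n$ converges to the required motion.
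\end{proof}

At one point of each attracting cycle take a linearizing coordinate, holomorphic in $g$. Mark in it one point of each critical orbit attracted to that cycle, and scale so that the first marked point is $1$. Let $G(g)$ list the multipliers and the positions of the other marked points. It has $2d-2-m$ entries.

\begin{Lem}\label{start}
Over a small neighborhood of $f$ there is a $D^0$-motion whose Beltrami coefficient near the attracting cycles is a holomorphic function of $G(g)$.
\end{Lem}

\begin{proof}
The marked points are distinct on the quotient tori. Take a real-affine stretch of each torus and add smooth displacements supported near the marked points. This gives a motion $\psi$ near the cycles which conjugates the dynamics, respects the tails of the critical orbits and has the stated coefficient. For $g$ near $f$ it lifts to any given compact forward invariant part $A$ of the basins.

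Put $Z=\La(D^0)\sm D^0$. By Lemma~\ref{away} we can take $A$ so large that $f$ is expanding, in an adapted metric, near the closure of $Z\sm A$. For $z\in Z\sm A$, define $\psi_g(z)$ by composing the local inverse branches of $g$ along the orbit of $z$ until it enters $A$, or as a limit if it never does. By expansion, $\psi_g$ is close to the identity and injective on $Z$. Set $\psi_g(v)=v(g)$ on $\VV$, extend by Theorem~\ref{ext} and apply Lemma~\ref{glue}.
\end{proof}

Given a motion $h$ based at $f$ and a level $i$, define $F=F^{h,i}:\Delta\to\C^{2d-2}$ as follows. It has the coordinates
\[
F_v(g)=\frac{v(g)-h_g(v)}{h_g(v+s_v^i)-h_g(v)},\qquad v\in\VV,
\]
and the remaining coordinates are $\theta^{-i}(G(g)-G(f))$. We use the maximum norm, and $\mathbb P(r)$ denotes the polydisk of radius $r$ about $0$.

\begin{Lem}\label{step}
Let $h$ be a $D$-motion, and let $D'$ be subordinate to $D$ and of size $s^{i+1}$. Suppose that $\|\mu_g\|_\infty+|F^{h,i+1}(g)|\leq1/C$ on $\Delta$. Then there is a $D'$-motion $h'$, equal to $h$ on $\La(D)$, with
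\[
\|\mu'_g\|_\infty\leq C\bigl(\|\mu_g\|_\infty+|F^{h,i+1}(g)|\bigr).
\]
\end{Lem}

\begin{proof}
Let $h^\mu$ be the normalized solution of the Beltrami equation. Move $\hat\C\sm D'$ by $h^\mu$, and move $v\in\VV$ to $h^\mu(v)+t_v(h^\mu(v+s_v^{i+1})-h^\mu(v))$. By \eqref{qc}, this is a holomorphic motion over a ball of absolute radius in the space of pairs $(\mu,t)$. Extend it by Theorem~\ref{ext}, substitute $\mu=\mu_g$ and $t_v=F_v(g)$, and apply Lemma~\ref{glue}. We get $h'=h$ on $Z$, and hence on $\La(D)\subset f^{-1}(Z\sm D)$ by uniqueness of lifts.
\end{proof}

Starting from Lemma~\ref{start}, we obtain $D^i$-motions $h^i$ over shrinking neighborhoods of $f$. For $\xi\in T_f\NN$, let $w_i$ be the derivative of $h^i$ along $\xi$, and put
\[
N_i=\|\db w_i\|_\infty,\qquad t_i=|dF^{h^i,i+1}(\xi)| .
\]
The next result says that the critical values eventually move faster than their surroundings.

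\begin{Prop}\label{trans}
There is $i$ such that $t_i>N_i$ for all $\xi\neq0$.
\end{Prop}

\begin{proof}
By Lemma~\ref{step}, $N_{i+1}\leq C(N_i+t_i)$ and $w_{i+1}=w_i$ on $\La(D^i)$. On a component $P$ of the complement, the Cauchy transform and the maximum principle give
\begin{equation}\label{diff}
|w_{i+1}-w_i|\leq C(N_i+t_i)\diam P .
\end{equation}
The $v$-coordinate of $dF^{h^i,i+1}(\xi)$ is $(\dot v-w_i(v))/s_v^{i+1}$. Hence \eqref{small} and \eqref{diff} imply
\[
t_{i+1}\geq\theta^{-\al}t_i-(N_i+t_i).
\]
So the inequality $t_i>N_i$ persists once it holds. It is an open condition on $\xi$. By compactness of the unit sphere, it suffices to show that $\xi=0$ if $t_i\leq N_i$ for all $i$.

In that case $N_i\leq\Gamma^iN_0$, where $\Gamma$ depends only on $d$. It follows that $dG(\xi)=0$, so every $w_i$ is holomorphic near the attracting cycles. By \eqref{decay} and \eqref{diff}, the $w_i$ converge locally uniformly on $\C$ to a field $w=w_0+O_f(1+|z|)$. Identify $\xi$ with the variation of $f$. The equation $w_i\circ f-f'w_i=\xi$ holds outside $V^i$, so
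\begin{equation}\label{equi}
w\circ f-f'w=\xi .
\end{equation}

We show that $\db w$ is a function. For the domains $U$ of step $k$ in Lemma~\ref{walk}, put
\[
u_k=w_k+\sum_U\mathbf 1_U\,(f^{n_U})^*(w_{i_U}-w_k).
\]
Each summand vanishes on $\partial U$, because $\partial V^i\subset\La(D^i)$. The orbit of $U$ avoids $V^k$ before time $n_U$, so $\db w_k=(f^{n_U})^*\db w_k$ on $U$. Therefore $\db u_k=(f^{n_U})^*\db w_{i_U}$ on $U$, and $|u_k-w_k|\leq C\Gamma^kN_0\diam U$ there. The points which have stopped avoid $V^k$ forever and almost all lie in the basins, so $\db u_k=0$ almost everywhere on them. By Lemma~\ref{walk}, $u_k\to w$ uniformly on $V^0$, and
\[
\int_{V^0}|\db u_k|^2\leq N_0^2\sum_U\Gamma^{2i_U}\area U
\]
is bounded. Thus $\db w\in L^2(V^0)$.

An iterate of $V^0$ covers the sphere. By \eqref{equi}, outside a finite set $\db w$ is a locally square integrable invariant Beltrami form, and it vanishes on the Fatou set. If it were not zero, its argument would be an invariant line field on $J(f)$. So $w$ is entire. It is $O_f(|z|\log|z|)$ at infinity and vanishes at $0$ and $1$. Hence $w=0$ and $\xi=0$.
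\end{proof}

\section{Charts and parameter exclusion}

\begin{Def}
A {\em chart} at $f\in E$, of level $i$ and radius $\ka$, is a $D$-motion $h$ over $\Delta$ such that $D$ has size $s^i(f)$, the map $F=F^{h,i}:\Delta\to\mathbb P(\ka)$ is biholomorphic, and $\|\mu_g\|_\infty\leq C_1\ka$. A map $g\in E\cap\Delta$ is {\em admissible} for the chart if $|F(g)|\leq\ka/2$ and
\[
\tfrac14 s_v^i(g)\leq|h_g(v+s_v^i(f))-h_g(v)|\leq4s_v^i(g),\qquad v\in\VV .
\]
\end{Def}

The constant $C_1=C_1(d)$ is fixed in the next lemma. When one chart is built from another, we keep the same function $G$. We shall use a standard consequence of the Cauchy estimates. If a holomorphic map on $\mathbb P(2r)$ is within $O(\theta r)$ of the identity, then it is injective on $\mathbb P(3r/2)$, its derivative there is close to the identity, and its image contains $\mathbb P(r)$.

\begin{Lem}\label{close}
Let $\ka\leq\ka_0$, and let $\hat h$ be a $\hat D$-motion based at $f\in E$, where $\hat D$ satisfies \eqref{rough} for $s^i(f)$. Suppose that $\hat F=F^{\hat h,i+1}$ is a biholomorphism onto $\mathbb P(4\ka)$ and that $\|\hat\mu_g\|_\infty\leq8\ka$. Then there is a chart $h'$ at $f$, of level $i+1$ and of any radius in $[\ka,2\ka]$, with $F'=\hat F+O(\theta\ka)$. The denominators of $F'_v$ and $\hat F_v$ have ratio $1+O(\theta)$.
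\end{Lem}

\begin{proof}
Lemmas~\ref{nice} and \ref{step} give a motion $h'$ with $\|\mu'_g\|_\infty\leq C_1\ka$. By \eqref{small}, there are points of $\La(\hat D)$ within $(\eta/\theta)s_v^{i+1}$ of $v$ and of $v+s_v^{i+1}$. At these two points $h'=\hat h$. Normalize both maps by them and apply \eqref{qc}. Then the values of $h'_g$ and $\hat h_g$ at $v$, and at $v+s_v^{i+1}$, differ by $O(\ka\sqrt{\eta/\theta})$. This gives both estimates, and we restrict $h'$ to the preimage of the desired polydisk.
\end{proof}

For $g$ admissible for a chart of level $i$, put
\[
\beta_v(g)=\frac{s_v^{i+1}(g)}{h_g(v+s_v^i(f))-h_g(v)},\qquad\text{so that}\quad \theta/4\leq|\beta_v(g)|\leq4\theta^\al .
\]
Let the other coordinates of the vector $\beta(g)$ equal $\theta$. Let $A_{g,v}$ be the affine map sending $h_g(v)$ and $h_g(v+s_v^i(f))$ to $0$ and $1$. Then $F_v(g)=A_{g,v}(v(g))$, and by \eqref{qc},
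\begin{equation}\label{affine}
A_{g,v}\bigl(h_g(v+s_v^i(f)\zeta)\bigr)=\zeta+O(\ka|\zeta|^{1/2}),\qquad|\zeta|\leq3 .
\end{equation}

\begin{Lem}\label{child}
Let $f_1$ be admissible for a chart of level $i$ and radius $\ka\leq\ka_0$. Then there is a chart at $f_1$, of level $i+1$ and of any radius in $[\ka,2\ka]$, on which
\begin{equation}\label{rescale}
F'=\frac{F-F(f_1)}{\beta(f_1)}+O(\theta\ka)
\end{equation}
coordinatewise. Suppose that $g$ is admissible for the old chart, that $|F(g)-F(f_1)|\leq\ka|\beta(f_1)|/4$ and that $1/2\leq|\beta(g)/\beta(f_1)|\leq2$, both coordinatewise. Then $g$ is admissible for the new chart.
\end{Lem}

\begin{proof}
The set $\hat D=h_{f_1}(D)$ is nice for $f_1$ and satisfies \eqref{rough} for $s^i(f_1)$. Moreover, $\hat h_g=h_g\circ h_{f_1}^{-1}$ is a $\hat D$-motion based at $f_1$. Restrict it to the region where $(F-F(f_1))/\beta(f_1)\in\mathbb P(8\ka)$. There the Cauchy estimates give
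\[
\|\hat\mu_g\|_\infty\leq2\|\mu_g-\mu_{f_1}\|_\infty\leq C\theta^\al\ka\leq\ka .
\]
Let $y$ and $y^+$ be the preimages under $h_{f_1}$ of $v(f_1)$ and $v(f_1)+s_v^{i+1}(f_1)$. Then $|y-v|\leq\ka s_v^i(f)$, and \eqref{affine} gives
\[
\hat F_v(g)=\frac{F_v(g)-A_{g,v}(h_g(y))}{A_{g,v}(h_g(y^+))-A_{g,v}(h_g(y))}
=\frac{F_v(g)-F_v(f_1)+O(\ka^{3/2})}{\beta_v(f_1)+O(\ka)} .
\]
Since $\ka\leq\theta^{10}$, the map $\hat F$ satisfies \eqref{rescale}. So it maps a subregion biholomorphically onto $\mathbb P(4\ka)$, and Lemma~\ref{close} gives the chart. For $g$ as in the statement, \eqref{rescale} shows that $g$ lies in the new chart with $|F'(g)|\leq\ka/2$. The denominator of $F'_v(g)$ has modulus $(1+O(\theta))\,s_v^{i+1}(g)\,|\beta_v(f_1)/\beta_v(g)|$, so $g$ is admissible.
\end{proof}

By Proposition~\ref{trans} and the inverse function theorem, Lemma~\ref{close} applies at each $f\in E$ to $h^i$, for some $i$ and some small $\ka$. Using Lemma~\ref{child} repeatedly with $f_1=f$, we increase the radius to $\ka_0$. From now on all charts have this radius.

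Split $E$ according to the level $i$ of this chart and the dyadic size of the entries of $s^i(f)$. Within one class, all maps near $f$ are admissible for the chart at $f$. Hence there are countably many {\em root} charts such that each map in $E$ is admissible for one of them.

We now describe the excluded parameters. Let $Y(g)=\bigcup_{n\geq1}g^{-n}(\VV(g))$. For generic $g$, each $z\in Y(g)$ has a unique order $n$. Let $\sep(z)$ be its distance to the other points of $Y(g)$ of order at most $n$.

\begin{Def}
The level $i$ is {\em bad} for $g\in E$ if there are $v\in\VV(g)$ and $z\in Y(g)$ with $|z-v|\leq\ka_0s_v^{i+1}(g)$ and $\sep(z)\geq\ka_0s_v^i(g)$.
\end{Def}

\begin{Lem}\label{bad}
For a chart of level $i$ there are sets $T_v\subset\C$, each of at most $C$ points, with the following property. If $i$ is bad for an admissible $g$, then $\dist(F_v(g),T_v)\leq2\ka_0|\beta_v(g)|$ for some $v$.
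\end{Lem}

\begin{proof}
Let $v$ and $z$ be as in the definition, with $z$ of order $n$. No $g^j(z)$ with $0<j<n$ lies in $h_g(D)$. Otherwise \eqref{small} would give a point of order $j$ within $\eta s_v^i(g)<\sep(z)$ of $z$. Hence $z'=h_g^{-1}(z)$ has order $n$ for $f$, and $h_{g^*}(z')$ has order $n$ for every admissible $g^*$. Write $z'=v+s_v^i(f)\zeta$. By \eqref{affine}, $|\zeta|\leq\ka_0$ and $|F_v(g)-\zeta|\leq2\ka_0|\beta_v(g)|$.

Let $T_v$ be the set of all $\zeta$ obtained in this way. Given two of them, move both points by the $h_g$ belonging to the one of larger order. The bound on $\sep$ and \eqref{affine} show that they are $\ka_0/8$ apart. So $\#T_v\leq C$.
\end{proof}

\begin{Prop}\label{exclude}
For all $f\in E$ outside a set of Hausdorff dimension at most $4d-4-\al\vep/4$, the number of bad levels below $n$ is at most $\vep n+C_f$ for all $n$.
\end{Prop}

\begin{proof}
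Fix a root chart. Constants $C_*$ may depend on it. We build a tree of charts, each with a set of admissible maps assigned to it. The root gets all its admissible maps.

Classify the maps $g$ assigned to a chart by the vector $b$ of powers of $2$ with $b\leq|\beta(g)|<2b$. Then classify them by the cell containing $F(g)$ in a product of square grids with sides $\ka_0b_j/10$. Pick $f_1$ in each non-empty class. By Lemma~\ref{child}, the whole class is admissible for a chart at $f_1$, and we assign it to this child. Call the child {\em bad} if the parent's level is bad for some map in the class.

Put $p=\prod_jb_j^2$. By \eqref{rescale}, the real Jacobian of $F\circ(F')^{-1}$ is at most $Cp$. There are at most $C\ell^m$ vectors $b$. For each there are at most $C/p$ children, and by Lemma~\ref{bad} at most $C\theta^{2\al}/p$ of them are bad. Give a child the weight $Cp$, multiplied by $\theta^{-\al}$ if it is bad. Then the children of any chart have total weight at most $C\ell^m$. Hence the charts of generation $n$ with at least $\vep n$ bad charts in their line of descent have total volume at most
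\[
C_*(C\ell^m\theta^{\al\vep})^n\leq C_*\theta^{\al\vep n/2}.
\]

By \eqref{rescale}, $\|dF\|\leq C_*(C/\theta)^n$ on a chart of generation $n\geq1$. So the chart contains the ball of radius $\theta^{2n}/C_*$ about each map assigned to it. The maps with at least $\vep n$ bad levels in the first $n$ generations are therefore covered by $C_*\theta^{\al\vep n/2-2n(4d-4)}$ balls of radius $\theta^{2n}$. Those for which this happens for infinitely many $n$ form a set of the stated dimension.
\end{proof}

\section{Deep returns and the growth of the derivative}\label{growth}

\begin{Prop}\label{CE}
If $f\in E$ has at most $\vep n+C_f$ bad levels below $n$ for all $n$, then $f$ is Collet--Eckmann.
\end{Prop}

We now use the spherical metric along orbits. Near $v\in\VV$ it is asymptotically a constant multiple of the Euclidean one, and we convert the radii $s^i_v$ accordingly. Fix a small $r_0$, with $4r_0\leq s^0$. For $v\in\VV$ and $n\geq1$ put
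\[
y_n=f^n(v),\qquad d_n=\dist(y_n,\VV),\qquad x_n=\log(1/d_n).
\]
For $0\leq j\leq n$, let $W_j(n,r)$ be the pullback of $B(y_n,r)$ of order $n-j$ containing $y_j$. Let $\rho_n$ be the supremum of the $r\leq r_0$ for which no $W_j(n,r)$ with $0<j<n$ contains a critical value. Put
\[
\bar\rho_n=\min(\rho_n,d_n),\qquad k_n=\log\frac{|(f^n)'(v)|}{\bar\rho_n},\qquad q_n=\log^+\frac{\rho_n}{d_n}.
\]
The pullback $W_0(n,\bar\rho_n)$ is univalent, and $e^{-k_n}$ is its scale at $v$. We call $n$ a {\em deep return} if $q_n\geq12\ell$. Let $Q_n$ be the sum of $q_j$ over the deep returns $j\leq n$.

\begin{Lem}\label{deep}
We have $Q_n\leq C\vep k_n+C_f$, and $x_j\leq C\vep k_n+C_f$ for $j\leq n$.
\end{Lem}

\begin{proof}
Let $j\leq n$ be a deep return. The domain $W_0(j,\rho_j)$ contains exactly one point $z_j\in Y(f)$ of order at most $j$, and its order is $j$. By \eqref{koebe}, $|z_j-v|\leq Ce^{-q_j/2}\sep(z_j)$. So the interval $I_j=(2|z_j-v|,\sep(z_j))$ has logarithmic length at least $q_j/3$.

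If $j<j'$ are deep returns, then $\sep(z_{j'})\leq|z_j-v|+|z_{j'}-v|$, so $\sep(z_{j'})\leq2|z_j-v|$. Thus the $I_j$ are disjoint and decrease to $0$. They lie above $e^{-k_n}/C_f$ by the Koebe theorem, since $W_0(n,\bar\rho_n)$ contains no point of $Y(f)$ of order at most $n$. With at most $C_f$ exceptions, which do not depend on $n$, the interval $I_j$ contains at least $q_j/(6\ell)$ of the intervals $[\ka_0s_v^{i+1},\ka_0s_v^i]$. Each such $i$ is bad, and $i\leq k_n/(\al\ell)+C_f$. This proves the bound on $Q_n$.

Let $i_n$ be the largest $i$ with $d_n\leq s^i_{v'}$, where $v'\in\VV$ is nearest to $y_n$. Put $i_n=0$ if there is none. Then $x_n\leq\ell i_n+C_f$, so it suffices to show that $\al\ell i_n\leq Q_n+C_f$. This is clear if $d_n\geq r_0$ or $\rho_n=r_0$. Otherwise let $r=2\max(\rho_n,d_n)=2e^{q_n}d_n$. Then $B(y_n,r)\subset B(v',s^i_{v'})$ for some $i\geq i_n-q_n/(\al\ell)-2$. Some $W_j(n,r)$ with $0<j<n$ contains a critical value. By \eqref{small} and the choice of $M$,
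\[
i_j\geq i+30/\al\geq i_n-(q_n-12\ell)/(\al\ell).
\]
The bound follows by induction on $n$.
\end{proof}

\begin{Lem}\label{bc}
For small $r$, every pullback $P$ of $B(v',3r)$, $v'\in\VV$, with $\dist(P,\VV)\leq r^2$ has $\diam P<r^2$.
\end{Lem}

\begin{proof}
Suppose that $\dist(P,v)\leq r^2\leq\diam P$. Let $s=s^i$, where $i$ is largest with $3r\leq s^i_{v'}$. All entries of $s$ are at most $C_fr^\al$. Apply Lemma~\ref{first} with $L=C_0+1$ and $L'=M/4$. It gives a time $n$, a value $v''$ and a domain $P^+$ with $\diam P\leq CM^{-1/2}\dist(P,\partial P^+)$. So $v\in P^+$. By the Schwarz lemma, $y_n\in B(v'',Ms_{v''}/20)$ and $|(f^n)'(v)|\leq C_fr^{-2}$. In particular $\rho_n\geq d_n$. Hence
\[
x_n\geq\al\log(1/r)-C_f,\qquad k_n\leq x_n+2\log(1/r)+C_f .
\]
Since $\vep$ is small, this contradicts Lemma~\ref{deep} for small $r$.
\end{proof}

A map is {\em backward contracting} if the following holds for every $R>1$ and all small $\delta$. Each pullback, of order at least $0$, of the critical component of $f^{-1}(B(v,R\delta))$, $v\in\VV$, which comes within $\delta$ of a critical value has diameter less than $\delta$. Lemma~\ref{bc} implies this property, so we may use the next result.

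\begin{Thm}[Rivera-Letelier and Shen {\cite[Theorem A]{RLS}}]\label{shrink}
Let $f$ be backward contracting, without indifferent cycles, and expanding away from the critical points in the sense of Lemma~\ref{away}. Then there is $r>0$ such that the pullbacks of order $n$ of the disks $B(y,r)$, $y\in J(f)$, have diameter at most $C_fn^{-2}$.
\end{Thm}

In particular, all pullbacks of a disk centered in $J(f)$ are uniformly small when its radius is small, and $k_n\to\infty$. We may decrease $r_0$, since Lemma~\ref{deep} holds for every small $r_0$.

\begin{proof}[Proof of Proposition~\ref{CE}]
Call $n$ {\em free} if $\rho_n=r_0$. The time $1$ is free. By Theorem~\ref{shrink} and \eqref{koebe}, there is $N$ such that $\diam W_0(n,r_0)\leq\frac12\diam W_0(n',r_0)$ whenever $n'\leq n-N$ is free. So there are at most $C_f(k_n+C_f)$ free times up to $n$.

We cut the other times into bound periods, using shrinking neighborhoods as in \cite{Pr} and \cite{GS}. Suppose that $n$ is not free and that $r>\rho_n$ is small. Let $j\geq1$ be least such that $W=W_{n-j}(n,(1+1/j)r)$ contains a critical value $v'$. Put $n'=n-j\geq1$, so that $d_{n'}\leq\diam W$. By minimality of $j$, \eqref{koebe} applies to the disk of radius $(1+1/(j-1))r$, or $3r$ if $j=1$. Together with the Schwarz lemma it gives $|(f^j)'(v')|\diam W\leq Cj^Cr$. Theorem~\ref{shrink} gives $\diam W\leq1/j$. Therefore
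\begin{equation}\label{link}
j\leq e^{x_{n'}},\qquad \log|(f^j)'(v')|+\log(1/r)\leq Cx_{n'} .
\end{equation}
If $r\geq2d_n$, then Lemma~\ref{bc} also gives $x_{n'}\geq2\log(1/r)$.

Start at a time $n_0$ which is not free, with $r=2\rho_{n_0}$, and obtain $n_1<n_0$. Continue from $n_a$ with $r=2e^{q_{n_a}}d_{n_a}$ until a free time $n_p$ is reached. We call $[n_p,n_0]$ a {\em bound period}. If $r_0$ is small, all these radii are small and $x_{n_a}\geq4(12\ell+1)$ for $a\geq1$. We have
\[
x_{n_{a+1}}\geq2(x_{n_a}-q_{n_a}-\log2)\quad(1\leq a<p),\qquad x_{n_p}\leq q_{n_p}+\log(1/r_0).
\]
Let $X=\sum_{a\geq1}x_{n_a}$, and let $Q$ be the sum of $q_j$ over the deep returns in the period. Summing these inequalities, and absorbing the returns that are not deep, we get
\[
X\leq4Q+4\log(1/r_0).
\]
So either $X\leq8Q$, or $X\leq8\log(1/r_0)$. In the second case the period has length at most $C_f$, by \eqref{link}.

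We prove by induction on $n$, for all $v\in\VV$ together, that
\begin{equation}\label{ind}
\log|(f^n)'(v)|\geq\la n-T .
\end{equation}
Here $T\geq1$ and $0<\la\leq e^{-T}$ will be chosen at the end, and the constants $C_f$ do not depend on them.

Assume \eqref{ind} for times below $n$. In \eqref{link} we then have $j\leq Cx_{n'}/\la$. This follows from the second inequality if $x_{n'}\geq T$, and from the first otherwise. So a bound period has length at most $CQ/\la+C_f$. Going backwards from $n$, split $[1,n]$ into single free times and disjoint bound periods, each of which contains a free time. By Lemma~\ref{deep},
\[
\la n\leq\la C_f(k_n+C_f)+CQ_n\leq k_n/4+C_f,
\]
provided that $\la\leq\la_0(f)$.

Next, $\log(1/\bar\rho_n)\leq k_n/4+T+C_f$. This follows from Lemma~\ref{deep} if $\bar\rho_n$ equals $d_n$ or $r_0$. Otherwise we first use \eqref{link} with $r=2\rho_n$, and \eqref{ind} for $j$. Hence
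\[
\log|(f^n)'(v)|=k_n-\log(1/\bar\rho_n)\geq\la n-T+(k_n/2-C_f).
\]
This proves \eqref{ind} when $k_n\geq2C_f$. Only finitely many pairs $(v,n)$ have $k_n<2C_f$. Choose $T$ so that \eqref{ind} holds for them with $\la=1$, and take $\la=\min(\la_0(f),e^{-T})$.
\end{proof}

\section{Conclusion and proof of Theorems \ref{A} and \ref{B}}

By Propositions~\ref{exclude} and \ref{CE}, the maps in $E$ which are not Collet--Eckmann have codimension at least $\al\vep/4$ in $\NN$. With the reductions of Section~1, this proves Theorem~\ref{B}.

For Theorem~\ref{A} it remains to show that almost every Collet--Eckmann map in $E$ is stochastic. Fix such a map $f$, and let $v=f(c)\in\VV$. For $\xi\in T_f\Rat_d$ put
\[
\tau(\xi)=\sum_{j\geq0}\frac{\xi(f^j(c))}{(f^j)'(v)} .
\]
The following lemma is of a known type (\cite{Av}, \cite{Le}), and we include the short proof.

\begin{Lem}
The functional $\tau$ is not zero.
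\end{Lem}

\begin{proof}
For a vector field $w$ on $\hat\C$ with bounded $\db w$, put $S(w)=\sum_{j\geq0}w(y_j)/(f^j)'(v)$, where $y_0=v$. Then $S\neq0$, since the $y_j$ are distinct. If $\db\tilde w=f^*\db w$, then $\xi=w\circ f-f'\tilde w$ is tangent to $\Rat_d$, and $\tau(\xi)=S(w)-S(\tilde w)$.

Suppose that $\tau=0$. Then $S$ vanishes on holomorphic fields. By the Cauchy formula, $S(w)=\int\phi\,\db w$ for an integrable quadratic differential $\phi\neq0$, and $f_*\phi=\phi$. Equality must then hold in $|f_*\phi|\leq f_*|\phi|$. So $|\phi|$ is a finite invariant measure, which is carried by $J(f)$, and $\bar\phi/|\phi|$ defines an invariant line field. This is impossible.
\end{proof}

A Collet--Eckmann map has the following property (\cite{PR}, \cite{PRS}). For small $r$, the degree of $f^n$ on $W_0(n,r)$ is bounded along an infinite sequence of times $n$. For these $n$ put $W_j=W_j(n,r/4)$ and $\delta_n=\diam W_0$, so that $\delta_n\to0$. By the Koebe theorem for bounded degree, $f^{n-j}$ has Lipschitz constant at most
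\[
\frac{C_f}{\diam W_j}\leq\frac{C_f}{\delta_n|(f^j)'(v)|}
\]
on the $(\diam W_j/C_f)$-neighborhood of $W_j$. Along a subsequence, $f^n(v+\delta_nu)$ converges near $u=0$ to a non-constant map $\varphi$ with $\varphi(0)\in J(f)$.

In local coordinates on $\Rat_d$, let $g=f+\delta_n\xi$ with $\xi$ in a small fixed ball, and put $z_j=g^j(v(g))$. Then $z_j$ is within $C_f\delta_n|\xi|$ of $f(z_{j-1})$. By induction on $j$, we have $z_j\in W_j$ and
\[
\dist\bigl(f^{n-j}(z_j),f^{n-j+1}(z_{j-1})\bigr)\leq C_f|\xi|/|(f^j)'(v)| .
\]
The right hand side is summable. For fixed $j$, the point $z_j$ equals $f^j(v+\delta_n\tau_j(\xi))$ up to an error of order $\delta_n^2$, where $\tau_j$ is the $j$-th partial sum of $\tau$. It follows that
\[
g^n(v(g))\longrightarrow\varphi(\tau(\xi))
\]
uniformly in $\xi$.

The image of $\varphi\circ\tau$ is a neighborhood of a point of $J(f)$. So for any open disk $O$, some $f^N\circ\varphi\circ\tau$ takes a value in $O$. Hence, for infinitely many $n$, a fixed fraction of the ball of radius $\delta_n$ about $f$ consists of maps $g$ for which the orbit of $v(g)$ meets $O$. Thus $f$ is not a density point of the set of maps for which this orbit avoids $O$.

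Let $O$ run through a countable base and apply the Lebesgue density theorem. For almost every generic Collet--Eckmann map which is not $K$-almost renormalizable, every critical value in $J(f)$ has a dense orbit. If there is no such critical value, then $f$ is hyperbolic. If there is one, then $J(f)=\hat\C$, so all critical values lie in $J(f)$ and $f$ is stochastic. This proves Theorem~\ref{A}. \qed

\end{document}
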